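\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{obs}[theorem]{Observation}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{\large\bf Digraphs of fixed degree that asymptotically attain the Moore bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A digraph of maximum out-degree $d$ and diameter $k$ has at most $M(d,k)=1+d+\cdots+d^k$ vertices.
For $d\ge 3$ the largest known examples have been the Kautz digraphs of 1968, with $d^k+d^{k-1}$ vertices,
and for $d=2$ the record has been $25\cdot 2^{k-4}$. For fixed $d$, both miss the bound by a constant factor.
We construct, for every $d\ge2$, digraphs of out-degree $d$ and diameter at most $k$ with
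$(1-O(\log k/\sqrt k))M(d,k)$ vertices, where the implied constant is absolute.
This solves the directed degree/diameter problem asymptotically.
It also shows that, for each $d$ and almost all $N$, the counting bound gives the exact minimum diameter
of a digraph with $N$ vertices and out-degree $d$.
The construction is explicit and has a routing algorithm that runs in time polynomial in $d$ and $k$.
\end{abstract}

\section{Introduction}

In an interconnection network each processor can send messages to only a few others, and the diameter
measures the longest delay. Counting the walks that leave a vertex gives a lower bound on the diameter
in terms of the degree and the number of vertices. A basic problem of network design is how closely
this bound can be approached.

Zhu \cite{Zhu} studied this problem for variants of the hypercube. His Z-cubes are $n$-regular, have $2^n$
vertices and have diameter $(1+o(1))n/\log_2n$, which matches the counting bound to first order.
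Randomly twisted hypercubes have the same asymptotic diameter \cite{ACDM}. Zhu also asked for the exact
diameter of the Z-cubes, and for an efficient way of finding shortest paths in them.

Since the order of a network is exponential in its diameter, it is a much finer problem to fix the degree
and the diameter and to maximize the order. This is the \emph{degree/diameter problem}, surveyed in \cite{MS},
and the counting bound is then called the \emph{Moore bound}. For undirected graphs, Cames van Batenburg and
Korsky \cite{CK} recently proved that the Moore bound is asymptotically attained when the diameter is fixed
and the degree tends to infinity. We are concerned with the opposite situation, where the degree is fixed
and the network grows, and with networks whose links are one-way.

Let $n_{d,k}$ be the largest order of a digraph with maximum out-degree at most $d$ and diameter at most $k$.
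For $d\ge2$ the Moore bound reads
$$n_{d,k}\le M(d,k)=1+d+\cdots+d^k=\frac{d^{k+1}-1}{d-1}.$$
Equality is impossible for $k\ge2$ \cite{PZ,BT}, and Kaur and Kumar \cite{KK} recently completed the proof that
the order $M(d,k)-1$ is impossible for $k\ge3$. In the other direction, the de Bruijn digraphs have $d^k$ vertices
and the Kautz digraphs \cite{Kautz} have $d^k+d^{k-1}$ vertices. For $d=2$ and $k\ge4$, the iterated line digraphs
of the Alegre digraph have $25\cdot2^{k-4}$ vertices \cite{FYA}. To our knowledge, no larger digraph has been found
for any $d$ and $k$; see \cite{MS,FS}, and \cite{CFS} for a recent attempt with $d=2$.

Passing to the line digraph shows that $n_{d,k+1}\ge d\,n_{d,k}$ \cite{FYA}. So $n_{d,k}/d^k$ has a limit as
$k\to\infty$, and this limit lies between $1+1/d$ and $d/(d-1)$. What is its value?

We prove that the value is $d/(d-1)$ for every $d\ge2$. More precisely, we construct digraphs $G_{d,k}$ which show that
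$$n_{d,k}\ge\left(1-O\Big(\frac{\log k}{\sqrt k}\Big)\right)M(d,k)$$
uniformly in $d$. For $d=2$ this raises the constant from $25/16$ to $2$, and for $d=3$ from $4/3$ to $3/2$.
Together with the Kautz digraphs, it gives $n_{d,k}/M(d,k)\to1$ whenever $d+k\to\infty$.

The result also determines the minimum diameter for almost every order. For $N$ vertices and out-degree $d$,
the minimum diameter is known to exceed the counting bound by at most one \cite{II}.
We show that, for each $d$, the two are equal for all $N$ outside a set of density zero.

The construction starts from the shift register behind the de Bruijn digraph. It uses two standard tools:
marker words, as in symbolic dynamics \cite{LM}, and Doeblin's argument for the mixing of a Markov chain.
The passage to other orders uses the partial line digraphs of Fiol and Llad\'o \cite{FL}.
The facts we need about these tools are proved below.

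Section 2 defines $G_{d,k}$. Section 3 bounds its diameter and order, and derives the consequences for minimum
diameter and for routing. Section 4 lists some problems that remain.

\section{The digraph $G_{d,k}$}

We first describe the idea. A vertex of the de Bruijn digraph remembers the last $k$ digits of a stream.
The walks of length exactly $k$ from a vertex already reach every vertex, so all shorter walks are wasted.
To approach the Moore bound, walks of different lengths must nearly always end at different vertices.

We achieve this by reading a stretch of the stream as a polynomial in $z$ with nonzero leading coefficient,
and remembering only its residue modulo $(z-1)^b$. Walks of different lengths then contribute polynomials of
different degrees, and together they cover the residues almost without repetition.
For this to work, these walks must measure exponents from a common origin of time.
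The origin is supplied by a clock that is driven by the stream. The clock ticks rarely, so that the origin seldom
changes, and irregularly, so that its state at the end of a walk puts almost no restriction on the length of the walk.

Fix $d\ge2$. A \emph{digit} is an element of the ring $Z_d=\{0,1,\ldots,d-1\}$ of integers modulo $d$, and a
\emph{word} is a finite string of digits. Put $\Gamma=32\cdot40^4$ and
$$\kappa=\lceil\log_2k\rceil,\qquad m=\lceil\sqrt k/\kappa\rceil,\qquad R=9\Gamma\kappa m,\qquad
L=\lfloor k/4\rfloor,\qquad K=k-R-2m.$$
Thus $R=O(\sqrt k)$. We assume $k\ge k_0$, where $k_0$ is an absolute constant large enough to ensure that
\begin{equation}\label{eq:par}
m\ge20,\qquad 20\kappa<k,\qquad \lfloor L/2\rfloor\ge k/10,\qquad K\ge2L+\kappa .
\end{equation}
Implied constants are absolute unless a subscript says otherwise.

\begin{definition}
Let $r=\lceil\log_dm\rceil$, so that $d^{r-1}<m\le d^r$ and $1\le r<m$. The \emph{clock} is the following automaton.
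Its states are the words of length less than $r$, including the empty word $\varnothing$, and the \emph{counters}
$1,2,\ldots,2m-1-r$. On reading a digit $w$ it moves as follows.
\begin{itemize}
\item A word $u$ of length less than $r-1$ moves to the word $uw$.
\item A word $u$ of length $r-1$ moves to the counter $m+(v\bmod m)-r$, where $v$ is the integer with base $d$ expansion $uw$.
\item A counter $x>1$ moves to the counter $x-1$, and the counter $1$ moves to $\varnothing$.
\end{itemize}
\end{definition}

The clock has fewer than $2d^{r-1}+2m<4m$ states. A \emph{run} on an interval of integer times is a sequence
of states $h_t$ and digits $w_t$ in which $w_t$ takes $h_t$ to $h_{t+1}$. Its \emph{length} is its number of digits.
We write $\omega[t,t']$ for the part of a run $\omega$ from state $h_t$ to state $h_{t'}$.
A \emph{tick} is a time $t$ with $h_t=\varnothing$. The gap from a tick to the next one is $m+(v\bmod m)$, where $v$
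is given by the $r$ digits that follow the tick. Hence we have the following.

\begin{obs}\label{obs:ticks}
In every run, any $m$ consecutive times contain at most one tick, and any $2m$ consecutive times contain at least one.
\end{obs}

For a state $h$, let $g(h)$ be the minimum, over all states $h'$, of the number of words of length $R$ that take $h'$ to $h$.

\begin{lem}\label{lem:mix}
We have $g(h)\ge md$ for every state $h$, and $\sum_hg(h)\ge(1-1/m)d^R$.
\end{lem}
\begin{proof}
Feed the clock independent uniform digits, and let $\Pi$ be the transition matrix of the resulting Markov chain.
The gaps between ticks are independent, and each takes each value in $\{m,\ldots,2m-1\}$ with probability at least
$\lfloor d^r/m\rfloor/d^r\ge1/(2m)$.

Every integer $u\in[m,4m]$ is an ordered sum of five integers from $[0,m-1]$ in at least $(m/40)^4$ ways.
Indeed, choose the first four within $m/40$ of $u/5$. There are at least $\lfloor m/20\rfloor\ge m/40$ choices for each,
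and all five summands then lie in $[m/10,9m/10]$.

Start the chain at time $0$ in any state, and let $T_0<T_1<\cdots$ be its ticks. Then $0\le T_0<2m$.
If $8m\le t<9m$, then $t-T_0-5m\in[m,4m]$. Conditioning on $T_0$ gives
$$\Pr(T_5=t)\ge\frac{(m/40)^4}{(2m)^5}=\frac1{\Gamma m}.$$
Summing over these $m$ values of $t$, we obtain for all states $h',h$
\begin{equation}\label{eq:doeblin}
\Pi^{9m}(h',h)\ge\frac{\nu(h)}\Gamma,\qquad\text{where }\ \nu(h)=\frac1m\sum_{t=1}^m\Pi^t(\varnothing,h).
\end{equation}
Since $\nu$ is a probability distribution, $\Pi^{9m}=\Gamma^{-1}U+(1-\Gamma^{-1})V$, where $U$ and $V$ are stochastic
matrices and all rows of $U$ are equal. Expand $\Pi^R=(\Pi^{9m})^{\Gamma\kappa}$. Every term that contains a factor $U$
has equal rows, and the one remaining term has coefficient $(1-\Gamma^{-1})^{\Gamma\kappa}\le e^{-\kappa}\le1/m$.
Thus $\sum_h\min_{h'}\Pi^R(h',h)\ge1-1/m$, which is the second assertion.

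For every state $h$ there is a $t\in[1,m]$ with $\Pi^t(\varnothing,h)\ge1/(2m)$. For a nonempty word take $t$ to be its length.
For a counter $x\ge m-r$ take $t=r$. The smaller counters and $\varnothing$ are visited at fixed times in $[1,m]$
whenever the first gap equals $m$. So $\nu(h)\ge1/(2m^2)$. Applying (\ref{eq:doeblin}) to the last $9m$ steps gives
$g(h)\ge d^R/(2\Gamma m^2)$. Finally, $R\ge9\Gamma m$ implies
\begin{equation}\label{eq:Rlarge}
d^{R-1}\ge2^{R-1}\ge2\Gamma m^3,
\end{equation}
and so $g(h)\ge md$.
\end{proof}

The lemma lets us use $R$ digits to steer the clock to a prescribed state and, at the same time, to send a message. Let
$$J=\{2m,2m+1,\ldots,3m-1\},\qquad S=\big(J\times(Z_d\setminus\{0\})\big)\cup\{*\},\qquad q(h)=\lfloor g(h)/|S|\rfloor .$$
Here $|S|=m(d-1)+1\le md$, so $q(h)\ge1$. For each pair of states $h',h$, list the words of length $R$ that take $h'$ to $h$
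in lexicographic order. Assign to them the elements of $\{1,\ldots,q(h)\}\times S$ cyclically, in lexicographic order
with $*$ last. We call the element assigned to a word the \emph{code} of the corresponding run of length $R$.
The definition of $g$ gives the following.

\begin{obs}\label{obs:code}
For all states $h',h$, every element of $\{1,\ldots,q(h)\}\times S$ is the code of some run of length $R$ from $h'$ to $h$.
\end{obs}

Let $E=m\sum_hq(h)$ be the number of triples $(h,i,j)$ with $h$ a state, $1\le i\le q(h)$ and $j\in J$.
Since $m/|S|\ge(1-1/m)/(d-1)$, Lemma \ref{lem:mix} and (\ref{eq:Rlarge}) give
\begin{equation}\label{eq:E}
E\ge\frac m{|S|}\Big(1-\frac1m\Big)d^R-4m^2\ge\Big(1-\frac3m\Big)\frac{d^R}{d-1}.
\end{equation}

\begin{definition}\label{def:label}
Let $\beta$ be a run of length $\lambda\ge R+3m$. Number its times $0,1,\ldots,\lambda$, and call these numbers \emph{positions}.
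Let $(i,\sigma)$ be the code of $\beta[\lambda-R,\lambda]$. Define $j\in J$ and $c\in Z_d$ as follows.
\begin{itemize}
\item If $\sigma\ne*$, then $(j,c)=\sigma$.
\item If $\sigma=*$, then $c=0$, and $j$ is the tick of $\beta$ that lies in $J$. There is at most one such tick, and if there is none we put $j=2m$.
\end{itemize}
Let $\tau$ be the last tick of $\beta$ at or before position $j$. It exists by Observation \ref{obs:ticks}.
The \emph{label} of $\beta$ is $(i,j,P)$, where
$$P=\sum_{t=\tau}^{\lambda-R-1}w_tz^{t-\tau}+c\,z^{\lambda-R-\tau}\ \in Z_d[z].$$
\end{definition}

Next we specify which stretch of the stream receives a label. Let $s$ be the least integer with $20\kappa d^s\ge k$, and put
$a=\lfloor20\kappa d^s/k\rfloor$. Then $1\le s\le\kappa$ and $1\le a\le d-1$. A \emph{marker} is a word consisting of
$s-1$ zeros followed by one of the digits $1,\ldots,a$. Two different occurrences of markers cannot overlap.
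A random word of length $s$ is a marker with probability $p=ad^{-s}$, and
\begin{equation}\label{eq:p}
10\kappa/k\le p\le20\kappa/k .
\end{equation}

A \emph{history} is a run $\omega$ on all times $t\le0$. Its digits are $\ldots,w_{-2},w_{-1}$.
For a word $W$, let $\omega W$ be the history obtained by continuing $\omega$ with the digits of $W$, and then shifting
time so that the run again ends at $0$.

\begin{definition}
A time $t\le-L-s$ is a \emph{cut} of a history $\omega$ if $w_{t+L}w_{t+L+1}\cdots w_{t+L+s-1}$ is a marker.
Let $t_0,t_1$ be integers with
\begin{equation}\label{eq:type}
t_0<-K\le t_1,\qquad R+5m\le t_1-t_0\le L.
\end{equation}
We say that $\omega$ has \emph{type} $(t_0,t_1)$ if $t_0$ and $t_1$ are cuts and no time strictly between them is a cut.
\end{definition}

By (\ref{eq:par}) and (\ref{eq:type}) we have $t_1<L-K\le-L-s$, so the definition makes sense.
A history has at most one type, and it may have none. A cut is announced $L$ steps after it occurs.
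Since $t_0+L\ge t_1$, this delay has the following effect.

\begin{obs}\label{obs:delay}
Whether $\omega$ has type $(t_0,t_1)$ depends only on the digits of $\omega[t_1,0]$.
In particular, the last $K$ digits of $\omega$ determine whether it has a type, and which one.
\end{obs}

For a pair satisfying (\ref{eq:type}), let
\begin{equation}\label{eq:b}
b(t_0,t_1)=\min\{\,k-R+1+t_1,\ \ t_1-t_0-R-3m+1\,\}.
\end{equation}
Both terms are greater than $2m$.

\begin{definition}
If a history $\omega$ has no type, let $\Phi(\omega)=\omega[-K,0]$. If it has type $(t_0,t_1)$, let $(i,j,P)$ be the label
of $\omega[t_0,t_1]$, and let
$$\Phi(\omega)=\big(t_0,\ t_1,\ \omega[t_1,0],\ i,\ j,\ P\bmod(z-1)^{b(t_0,t_1)}\big).$$
The vertices of $G_{d,k}$ are the finitely many values of $\Phi$. Its arcs are the pairs $(\Phi(\omega),\Phi(\omega w))$,
where $\omega$ is a history and $w$ is a digit.
\end{definition}

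\begin{lem}\label{lem:deg}
The vertex $\Phi(\omega w)$ is determined by $\Phi(\omega)$ and $w$. Every vertex of $G_{d,k}$ has out-degree $d$, and there are no loops.
\end{lem}
\begin{proof}
Write $\omega'=\omega w$. Suppose first that $\omega$ has type $(t_0,t_1)$ with $t_1>-K$. Then $\omega'$ has type
$(t_0-1,t_1-1)$, and the run that receives a label is unchanged. Since $b(t_0-1,t_1-1)\le b(t_0,t_1)$, the new residue of $P$
is obtained by reducing the old one. The run $\omega'[t_1-1,0]$ is $\omega[t_1,0]$ continued by $w$. So $\Phi(\omega')$ is determined.

Otherwise $\omega$ has no type, or has a type with $t_1=-K$. In both cases $\Phi(\omega)$ contains $\omega[-K,0]$, so
$\omega'[-K-1,0]$ is known. By Observation \ref{obs:delay} we know whether $\omega'$ has a type, and which one.
If it has none, we are done. Suppose it has type $(t_0',t_1')$. If $t_0'<-K-1$, then $\omega$ has type $(t_0'+1,t_1'+1)$
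with $t_1'+1>-K$, which was the first case. Hence $t_0'=-K-1$. So all of $\omega'[t_0',0]$ is known, and it determines $\Phi(\omega')$.

A vertex records the last digit and the last state of its history. Therefore different digits lead to different
out-neighbors. There are no loops because the clock changes its state at every step.
\end{proof}

\section{The diameter and the order of $G_{d,k}$}

\begin{theorem}\label{main}
There is an absolute constant $C$ such that, for all $d\ge2$ and $k\ge k_0$, the digraph $G_{d,k}$ has out-degree $d$,
has diameter at most $k$, and has at least
$$\left(1-C\,\frac{\log k}{\sqrt k}\right)\frac{d^{k+1}}{d-1}$$
vertices.
\end{theorem}
\begin{proof}
The out-degree is given by Lemma \ref{lem:deg}. The other two assertions both rest on the next claim.

\begin{claim}\label{claim}
Let $b,\lambda$ be integers with $2m\le b\le\lambda-R-3m+1$. Let $h$ be a state, $1\le i\le q(h)$, $j\in J$ and $Y\in Z_d[z]$.
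For every history $\omega$ there is a word $W$ of length at most $b+R-1$ such that $\omega W$ ends in the state $h$, and the
last $\lambda$ steps of $\omega W$ have label $(i,j,P)$ with $P\equiv Y\pmod{(z-1)^b}$.
\end{claim}
\begin{proof}
In this proof we do not shift time, so the appended digits are $w_0,w_1,\ldots$.
We shall append $\ell+R$ digits for some $\ell$ with $0\le\ell\le b-1$. The last $\lambda$ steps then form a run $\beta$
on the times $\ell+R-\lambda,\ldots,\ell+R$. Position $\lambda-R$ of $\beta$ is the time $\ell$, and position $j$ is the time
$$\theta(\ell)=\ell+R-\lambda+j .$$
As $j\le3m-1$, the upper bound on $b$ gives $\theta(b-1)\le-1$. So all the times $\theta(\ell)$ belong to $\omega$.

Let $\tau$ be the last tick of $\omega$ at or before the time $\theta(b-1)$, and put $\ell_0=b-1-(\theta(b-1)-\tau)$.
By Observation \ref{obs:ticks} we have $0\le b-2m\le\ell_0\le b-1$. Whatever digits are appended, the following hold.
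\begin{itemize}
\item[(a)] If $\ell_0\le\ell\le b-1$, then $\tau\le\theta(\ell)\le\theta(b-1)$. So the last tick of $\beta$ at or before position $j$ occurs at the time $\tau$.
\item[(b)] If $\ell=\ell_0$, then $\theta(\ell)=\tau$. So position $j$ is a tick of $\beta$, and it is the only tick in $J$.
\end{itemize}

Put $X=\sum_{t=\tau}^{-1}w_tz^{t-\tau}$. This polynomial does not depend on $\ell$ or on the appended digits.
Modulo $(z-1)^b$ the element $z$ has the inverse $\sum_{t<b}(1-z)^t$. As $(z-1)^b$ is monic, there is a polynomial
$Q=Q_0+Q_1z+\cdots+Q_{b-1}z^{b-1}$ over $Z_d$ with
$$X+z^{|\tau|}Q\equiv Y\pmod{(z-1)^b}.$$
Choose $\ell=\max\{\ell_0,\deg Q\}$, with $\ell=\ell_0$ if $Q=0$. Append the digits $Q_0,\ldots,Q_{\ell-1}$.
Then, using Observation \ref{obs:code}, append $R$ digits that take the clock to $h$ and have code $(i,\sigma)$, where
$$\sigma=\begin{cases}(j,Q_\ell)&\text{if }Q_\ell\ne0,\\ *&\text{if }Q_\ell=0.\end{cases}$$
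If $Q_\ell=0$, then $\ell=\ell_0$ and (b) applies. So in both cases Definition \ref{def:label} returns the given $j$ and
$c=Q_\ell$. By (a), the polynomial in the label of $\beta$ is
$$P=X+z^{|\tau|}\big(Q_0+\cdots+Q_{\ell-1}z^{\ell-1}+Q_\ell z^\ell\big)=X+z^{|\tau|}Q .$$
We appended $\ell+R\le b+R-1$ digits, as required.
\end{proof}

We now bound the diameter. Call a tuple $y=(t_0,t_1,\rho,i,j,Y)$ \emph{admissible} if
\begin{itemize}
\item $t_0,t_1$ satisfy (\ref{eq:type}), and $\rho$ is a run on $[t_1,0]$ whose digits give the type $(t_0,t_1)$, in the sense of Observation \ref{obs:delay};
\item $1\le i\le q(h)$, where $h$ is the first state of $\rho$, and $j\in J$;
\item $Y$ is a residue modulo $(z-1)^b$, where $b=b(t_0,t_1)$.
\end{itemize}
Every vertex that comes from a history with a type is admissible.

Let $\omega$ be any history and $y$ any admissible tuple. By (\ref{eq:b}), Claim \ref{claim} applies with $\lambda=t_1-t_0$.
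Append to $\omega$ the word $W$ that it provides, and then the $-t_1$ digits of $\rho$. The resulting history $\omega'$ satisfies
$\omega'[t_1,0]=\rho$. Hence it has type $(t_0,t_1)$, and $\omega'[t_0,t_1]$ consists of the last $\lambda$ steps of $\omega W$.
Thus $\Phi(\omega')=y$. By (\ref{eq:b}), the number of appended digits is at most
$$b+R-1-t_1\le k .$$
So every admissible tuple is a vertex, and it is at distance at most $k$ from every vertex $\Phi(\omega)$.

Any other vertex $y$ is a run of length $K$ that comes from a history with no type. Append to $\omega$ a word of length $R$
that takes the clock to the first state of $y$, and then the digits of $y$. By Observation \ref{obs:delay} the resulting
history has no type, so its vertex is $y$. This takes $R+K\le k$ steps. Hence the diameter is at most $k$.

It remains to count admissible tuples. Call a pair $(t_0,t_1)$ satisfying (\ref{eq:type}) \emph{good} if $t_0\le-K-R-5m$.
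For a good pair,
$$t_1-t_0-R-3m+1\ge t_1+K+2m+1=k-R+1+t_1,$$
and so $b(t_0,t_1)=k-R+1+t_1$. Let $\pi(t_0,t_1)$ be the probability that independent uniform digits give the type $(t_0,t_1)$.
There are $\pi(t_0,t_1)d^{-t_1}$ choices for the digits of $\rho$. For each of them there are $E$ choices for $(h,i,j)$
and $d^{b(t_0,t_1)}$ choices for $Y$. Therefore
\begin{equation}\label{eq:count}
|V(G_{d,k})|\ge E\,d^{k-R+1}\sum_{(t_0,t_1)\text{ good}}\pi(t_0,t_1).
\end{equation}

Let $\alpha_t$ be the probability that $t$ given consecutive times contain no cut, with $\alpha_t=1$ for $t\le0$.
A cut at the $t$th of these times has probability $p$. It excludes cuts at the $s-1$ preceding times, because markers
do not overlap, and it is independent of all earlier cuts. Hence
$\alpha_{t-1}-\alpha_t=p\,\alpha_{t-s}\ge p\,\alpha_{t-1}$, and so $\alpha_t\le(1-p)^t$.
With $L'=\lfloor L/2\rfloor$, (\ref{eq:par}) and (\ref{eq:p}) give $\alpha_{L'}\le e^{-\kappa}\le1/k$.

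Suppose that each of the intervals $[-K-L',-K)$ and $[-K,-K+L')$ contains a cut, and that $(-K-R-5m,-K)$ contains none.
Then the last cut before $-K$ and the next cut form a good pair, and this pair is the type. So the sum in (\ref{eq:count})
is at least $1-2/k-(R+5m)p$. With (\ref{eq:E}) we obtain
$$|V(G_{d,k})|\ge\left(1-\frac3m-\frac2k-(R+5m)p\right)\frac{d^{k+1}}{d-1}.$$
Since $1/m\le\kappa/\sqrt k$, $R+5m=O(\sqrt k)$ and $p\le20\kappa/k$, the theorem follows.
\end{proof}

\begin{cor}
For all $d,k\ge2$,
$$0\le1-\frac{n_{d,k}}{M(d,k)}=O\left(\min\Big\{\frac1{d^2},\frac{\log k}{\sqrt k}\Big\}\right).$$
In particular, $n_{d,k}/M(d,k)\to1$ as $d+k\to\infty$, and $\lim_{k\to\infty}n_{d,k}/d^k=d/(d-1)$ for every $d\ge2$.
\end{cor}
\begin{proof}
The Kautz digraph has out-degree $d$, diameter $k$ and order $d^k+d^{k-1}>(1-d^{-2})M(d,k)$ \cite{Kautz,FYA}.
The second term in the minimum comes from Theorem \ref{main}. The values $k<k_0$ are absorbed in the implied constant.
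\end{proof}

Let $D(N,d)$ be the least diameter of a digraph with $N$ vertices and maximum out-degree at most $d$.
The Moore bound says that $D(N,d)$ is at least the least $k$ with $M(d,k)\ge N$, which is $\lceil\log_d((d-1)N+1)\rceil-1$.

\begin{cor}
Fix $d\ge2$. For all but $O_d(x\log\log x/\sqrt{\log x})$ of the positive integers $N\le x$,
$$D(N,d)=\lceil\log_d((d-1)N+1)\rceil-1 .$$
\end{cor}
\begin{proof}
Let $k>k_0$, let $G=G_{d,k-1}$, and let $N_0$ be the order of $G$. Suppose that $M(d,k-1)<N\le dN_0$.
We form a partial line digraph of $G$, as in \cite{FL}. For each vertex $v$ choose an arc $f(v)$ with head $v$.
As $N_0<N\le dN_0$, there is a set $F$ of exactly $N$ arcs that contains all the $f(v)$. Take $F$ as a new vertex set.
For each $uv\in F$ and each arc $vv'$ of $G$, join $uv$ to $vv'$ if $vv'\in F$, and to $f(v')$ otherwise.
The new digraph has out-degree $d$.

Let $uv,u'v'\in F$. A walk of length at most $k-1$ from $v$ to $u'$ in $G$ gives a walk of the same length from $uv$
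to an element of $F$ with head $u'$. That element is joined to $u'v'$. Hence $D(N,d)=k$, which is the asserted value.

By Theorem \ref{main}, the interval $(M(d,k-1),M(d,k)]$ therefore contains at most
$M(d,k)-dN_0=O(d^k\log k/\sqrt k)$ exceptions. Summing over $k\le\log_dx+1$ gives the result.
\end{proof}

The proof of Theorem \ref{main} also tells us how to route. The running time below is polynomial in the degree and
in the logarithm of the order.

\begin{cor}
Given two vertices $x,y$ of $G_{d,k}$, a walk of length at most $k$ from $x$ to $y$ can be found in time polynomial in $d$ and $k$.
For every $x$, this walk is the unique shortest path for all but an $O(\log k/\sqrt k)$ fraction of the vertices $y$.
\end{cor}
\begin{proof}
The number of words of a given length between two given states is an entry of a power of $d\,\Pi$, a matrix of order less than $4m$.
From these numbers we can compute $q$, and can convert between a word and its lexicographic rank one digit at a time.
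So codes can be computed, and runs with a given code can be found, in polynomial time.

Let $x=\Phi(\omega)$. When Claim \ref{claim} is applied with $\lambda\le L$, we have $\tau>\theta(b-1)-2m\ge-L$.
So its proof uses only $\omega[-L,0]$, and this run is recorded in $x$. The polynomial $Q$ is found by arithmetic
modulo $(z-1)^b$. This gives the digits of the walk, and the proof of Lemma \ref{lem:deg} gives its vertices.

There are $M(d,k)$ walks of length at most $k$ from $x$, and every vertex is the end of one of them.
So at most $M(d,k)-|V(G_{d,k})|$ vertices are the end of more than one.
\end{proof}

\section{Some questions and remarks}

Our estimates need $k$ to be very large, and they do not give a new record of practical size.
The error term comes from balancing two losses. The symbol $*$ costs a fraction $O(1/m)$ of the labels,
and the vertices just after a cut cost a fraction $O(Rp)$. We see no reason for this balance to be the best possible.

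\begin{question}
For fixed $d$, what is the order of magnitude of $1-n_{d,k}/M(d,k)$? What is the least $k$ with $n_{3,k}>3^k+3^{k-1}$?
\end{question}

As is usual in the directed degree/diameter problem, we have bounded only the out-degree. Most in-degrees are nevertheless
equal to $d$. Let $A$ be the adjacency matrix of $G_{d,k}$, let $\mathbf J$ be the all-ones matrix, and put
$\delta=M(d,k)-|V(G_{d,k})|$. Then $I+A+\cdots+A^k=\mathbf J+B$, where $B$ is nonnegative and has row sums $\delta$.
The left side commutes with $A$, so $\mathbf JA-d\,\mathbf J=AB-BA$. Any row of this identity shows that the in-degrees
$d^-(y)$ satisfy
$$\sum_y|d^-(y)-d|\le2d\delta .$$
So for fixed $d$, all but a vanishing fraction of the vertices have in-degree exactly $d$.
The construction does not control the remaining in-degrees.

\begin{question}
For fixed $d$, is the Moore bound asymptotically attained by digraphs in which every in-degree and every out-degree equals $d$?
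\end{question}

There is also a packing version of the problem. A digraph is \emph{$k$-geodetic} if each ordered pair of vertices is joined
by at most one walk of length at most $k$. If its minimum out-degree is $d$, it has at least $M(d,k)$ vertices.

\begin{question}
For fixed $d$, are there $k$-geodetic digraphs of out-degree $d$ with $(1+o(1))M(d,k)$ vertices?
\end{question}

Finally, our construction depends on the direction of the arcs, since the clock only runs forward and old digits are discarded.
It does not apply to undirected graphs. There, for fixed degree $d\ge3$, random regular graphs come within a factor $O_d(k)$
of the Moore bound \cite{BF}, and we know of nothing asymptotically better.

\begin{question}
For fixed $d\ge3$, are there undirected graphs of maximum degree $d$ and diameter $k$ with at least $c_d(d-1)^k$ vertices,
where $c_d>0$ does not depend on $k$?
\end{question}

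\end{document}
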